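# Equidistribution of Preperiodic Points over Finitely Generated Fields

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Shou-Wu Zhang [Zha] conjectured in 2006 that, for a polarized dynamical system over a finitely generated subfield of $\mathbb C$, the Galois orbits of a generic sequence of preperiodic points are equidistributed. Yuan and Zhang [YZ, §5.4, §6.1] extended the conjecture to all valuations of finitely generated fields. This paper has two parts.

(1) We prove the conjecture for curves in characteristic zero, at every valuation.

(2) In any dimension, we reduce the conjecture at a complex embedding to the convergence of one integral. This proves Zhang's conjecture for split endomorphisms of $(\mathbb P^1)^M$, and for a density-one set of periodic points of any endomorphism of $\mathbb P^M$.

Over number fields, the conjecture was proved for $\mathbb P^1$ by Baker–Rumely [BR06], Chambert-Loir [CL] and Favre–Rivera-Letelier [FRL06], and in general by Yuan [Yua]. Faber [Fab] and Gubler [Gub] treated divisorial valuations of function fields. These proofs need a product formula in which the given valuation has positive weight. The theorems of Moriwaki [Mor] and Chen–Moriwaki [CM] apply to fields such as $\mathbb Q(t)$, but they integrate over a family of complex embeddings. The version of the conjecture for small points is studied by Guo, Shang, Yang and Yuan [GSYY].

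We do not prove the full conjecture in dimension at least two, or in positive characteristic.

### 1.1 Curves at an Arbitrary Valuation

Let $k$ be $\mathbb Z$ or a field. Let $F$ be a finitely generated extension of $\mathbb Q$ or of $k$, respectively. A *valuation* is a real-valued absolute value, trivial on $k$ if $k$ is a field. Archimedean valuations are normalized to come from embeddings into $\mathbb C$. We extend each valuation $v$ to $\bar F$ and denote the completion by $\mathbb C_v$.

A *polarized dynamical system* $(X,f,L)$ over $F$ consists of a geometrically integral projective variety, an endomorphism, and an ample line bundle with $f^*L\cong L^{\otimes q}$, $q\ge2$. It has a canonical probability measure $\mu=\mu_{f,v}$ on the analytic space of $X$ over $\mathbb C_v$.

For a finite set $Z\subset X(\bar F)$, let $\nu_Z$ be the uniform probability measure on $Z$. If $Z$ is the Galois orbit of $x$, write $\nu_x$. A sequence is *generic* if each proper closed subvariety contains only finitely many of its terms.

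**Conjecture 1.1** (Zhang, Yuan–Zhang). *Let $(x_m)$ be a generic sequence of preperiodic points in $X(\bar F)$, and let $v$ be a non-trivial valuation of $F$. Then $\nu_{x_m}\to\mu_{f,v}$ weakly.*

**Theorem 1.2.** *Conjecture 1.1 holds if $\dim X=1$ and $F$ has characteristic zero.*

Smallness of the heights is not enough for this conclusion. Take $F=\mathbb Q(t)\subset\mathbb C$ and $f(z)=z^2$. For large $m$, the box principle gives a non-zero $P_m\in\mathbb Z[t]$ of degree and logarithmic height at most $m^{2/3}$, with $|P_m(t)|\le e^{-m}$. The Moriwaki heights of the points $P_m^{1/m}$ tend to zero, but all their conjugates lie in $|z|\le 1/e$.

We use instead that a preperiodic point has a lift on which every local height vanishes exactly. The potential of a Galois orbit then satisfies a maximum principle as a function of the valuation. In §2 we bound this potential at the valuations occurring in a product formula. In §3 we transfer the upper bound to an arbitrary valuation. In §4 we show that no mass remains in the Fatou set, and conclude by potential theory as in Brolin [Bro].

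### 1.2 Higher Dimension at a Complex Embedding

Let $F\subset\mathbb C$ be finitely generated over $\mathbb Q$, and let $(X,f,L)$ have any dimension. Replacing $L$ by a power, assume that a basis $s_0,\dots,s_M$ of its sections embeds $X$ in $\mathbb P^M$. Let $\|\cdot\|_f$ be the canonical metric of $L$. Put
$$\gamma=\frac12\log\sum_{i=0}^M\|s_i\|_f^2,\qquad \delta(x)=\int\gamma\,d\mu-\int\gamma\,d\nu_x .$$

**Theorem 1.3.** *For every real $C^2$ function $\varphi$ on $\mathbb P^M(\mathbb C)$ there is $C>0$ such that every generic sequence $(x_m)$ of preperiodic points satisfies*
$$\Big|\int\varphi\,d\nu_{x_m}-\int\varphi\,d\mu\Big|\le C\,\delta(x_m)+o(1).$$
*In particular $\liminf\delta(x_m)\ge0$, and $\nu_{x_m}\to\mu$ if and only if $\delta(x_m)\to0$.*

**Corollary 1.4.** *Let $F\subset\mathbb C$ be finitely generated over $\mathbb Q$.*

*(1) Conjecture 1.1 holds at this embedding for $f=(f_1,\dots,f_M)$ on $(\mathbb P^1)^M$, where the $f_i\in F(z)$ have the same degree $q\ge2$.*

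*(2) Let $f$ be an endomorphism of $\mathbb P^M_F$ of degree $q\ge2$, and let $\mathrm{Per}_j$ be the set of fixed points of $f^j$. For every continuous function $\varphi$,*
$$\lim_{j\to\infty}\frac1{|\mathrm{Per}_j|}\sum_{x\in \mathrm{Per}_j}\Big|\int\varphi\,d\nu_x-\int\varphi\,d\mu\Big|=0 .$$

These are proved in §5. The arithmetic input there is the equidistribution theorem of Yuan–Zhang for families over number fields.

## 2 Green's Functions and Discriminants

In this section and the next, $f\in F(z)$ has degree $d\ge2$, and the characteristic is arbitrary.

Call a sequence $(Z_m)$ *admissible* if each $Z_m$ is a finite Galois-stable set of preperiodic points and $|Z_m|\to\infty$. This property survives finite extension of $F$. So we may assume that $f$ has a homogeneous lift $\Phi=(\Phi_0,\Phi_1)$ over $F$ with $\mathrm{Res}(\Phi)=1$.

### 2.1 Preliminaries on Green's Functions

For a valuation $w$, let $\|\cdot\|_w$ denote the largest absolute value of a coordinate or coefficient. Let $\epsilon_w=1$ if $w$ is archimedean, and $\epsilon_w=0$ otherwise. The resultant identities give a constant $C_d\ge1$, depending only on $d$, such that
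$$\big|\log\|\Phi(A)\|_w-d\log\|A\|_w\big|\le c_w,\qquad c_w:=C_d\big(\log\max(1,\|\Phi\|_w)+\epsilon_w\big).$$
Hence $G_w(A)=\lim d^{-n}\log\|\Phi^n(A)\|_w$ exists for $A\neq0$, and
$$\big|G_w(A)-d^{-n}\log\|\Phi^n(A)\|_w\big|\le d^{-n}c_w\qquad(n\ge0).\tag{2.1}$$

For points $a,b$ with lifts $A,B$, the Green's function is
$$g_w(a,b)=-\log|A\wedge B|_w+G_w(A)+G_w(B).$$
It extends to the analytic projective line over $\mathbb C_w$. For a probability measure $\nu$ and a set $Z$ of $N\ge2$ points, put
$$u_\nu(z)=-\int g_w(z,y)\,d\nu(y),\qquad E_w(Z)=\frac1{N(N-1)}\sum_{x\ne y\in Z}g_w(x,y).$$
Write $u_{Z,w}$ when $\nu=\nu_Z$. We use the following facts from [BR06, §3] and [BR10, Chs. 8, 10].

**(G1)** The kernel $g_w$ is symmetric, lower semicontinuous and bounded below, and $u_\mu=0$.

**(G2)** For a probability measure $\nu$, one has $\iint g_w\,d\nu\,d\nu\ge0$, with equality only for $\nu=\mu$.

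**(G3)** The support of $\mu$ is the Julia set $J$.

**(G4)** Let $w$ be non-archimedean and let $\xi$ be a point of type II. Then $g_w(\xi,\cdot)$ is finite and continuous. Let $j_\xi(z,y)$ be the length of $[\xi,z]\cap[\xi,y]$. Then $j_\xi(z,\cdot)$ is $\mu$-integrable, and
$$u_\nu(z)-u_\nu(\xi)=\int j_\xi(z,y)\,d(\mu-\nu)(y).$$

All measures are Radon measures. Cluster points are taken in the sense of nets.

**Lemma 2.1.** *If $|Z_m|\to\infty$ and $E_w(Z_m)\to0$, then $\limsup_m\sup_z u_{Z_m,w}(z)\le0$.*

*Proof.* For a continuous function $h\le g_w$ on the product space,
$$\iint h\,d\nu_{Z_m}d\nu_{Z_m}\le |E_w(Z_m)|+\frac{\max|h|}{|Z_m|}\to0 .$$
Take the supremum over $h$. Every cluster point of $(\nu_{Z_m})$ then has energy at most zero, so $\nu_{Z_m}\to\mu$ by (G2).

If $z_m\to z$ along a subnet, then $\limsup u_{Z_m,w}(z_m)\le-\int h(z,\cdot)\,d\mu$ for each such $h$. The infimum of the right side is $u_\mu(z)=0$. Compactness finishes the proof. $\square$

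### 2.2 Discriminants of Preperiodic Sets

Let $x$ satisfy $f^i(x)=f^j(x)$ with $i>j$. After rescaling, a lift $\tilde x\in\bar F^2$ satisfies $\Phi^i(\tilde x)=\Phi^j(\tilde x)$. A $\Phi$-preperiodic lift of $x$ is unique up to a root of unity, and it satisfies
$$G_w(\tilde x)=0\quad\text{for every }w.\tag{2.2}$$

Let $Z$ be a Galois-stable set of $N\ge2$ preperiodic points. Automorphisms of $\bar F/F$ permute the lifts up to roots of unity. So for some integer $e\ge1$,
$$\Delta_Z=\prod_{x\ne y}(\tilde x\wedge\tilde y)^e\in F^\times,\qquad Q_Z(T)=\prod_x(T\wedge\tilde x)^e\in F[T_0,T_1].$$
By (2.2), for every $w$,
$$E_w(Z)=-\frac{\log|\Delta_Z|_w}{eN(N-1)},\qquad u_{Z,w}(a)=\frac{\log|Q_Z(A)|_w}{\deg Q_Z}-G_w(A).\tag{2.3}$$

If $c_w=0$, then $G_w=\log\|\cdot\|_w$, so every lift has norm one. Gauss's lemma gives
$$\|Q_Z\|_w=1\quad\text{if }c_w=0.\tag{2.4}$$

The next lemma is a weak form of Baker's inequality [Bak]. We repeat his determinant argument because we need the dependence on $w$.

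**Lemma 2.2.** *There are numbers $\eta_N\to0$, depending only on $d$ and $N\ge d^2$, such that $E_w(Z)\ge-\eta_Nc_w$ for every valuation $w$ and every set $Z$ of $N$ preperiodic points.*

*Proof.* Let $D=d^n$ be the largest power of $d$ with $D^2\le N$. The number $E_w(Z)$ is the average of $E_w$ over the subsets of size $D^2$. So we may assume $N=D^2$.

Write $\Phi^n=(\Psi_0,\Psi_1)$, and consider the $D^2$ forms of degree $D^2-1$
$$B_{ij}=T_0^iT_1^{D-1-i}\,\Psi_0^j\Psi_1^{D-1-j},\qquad 0\le i,j<D .$$
They are linearly independent over any field in which $\mathrm{Res}(\Phi)\ne0$. Indeed, suppose $\sum_j H_j\Psi_0^j\Psi_1^{D-1-j}=0$ with $\deg H_j=D-1$. Then $\Psi_1$ divides $H_{D-1}$, so $H_{D-1}=0$. Now divide by $\Psi_1$ and repeat.

Their determinant in the monomial basis is an integer polynomial in the coefficients of $\Phi$. By the above, it becomes a unit after inverting the irreducible polynomial $\mathrm{Res}$. Hence it is a power of $\mathrm{Res}$ up to sign, and it equals $\pm1$ for our $\Phi$. Vandermonde's formula gives
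$$\prod_{\{x,y\}\subset Z}\tilde x\wedge\tilde y=\pm\det\big(B_{ij}(\tilde x)\big).$$

By (2.1) and (2.2), both $\|\tilde x\|_w$ and $\|\Phi^n(\tilde x)\|_w$ are at most $e^{c_w}$. Each entry is therefore at most $e^{2Dc_w}$, and
$$\log|\det|_w\le 2D^3c_w+\epsilon_w\log (D^2)!\le4D^3c_w .$$
There are at least $3D^4/8$ pairs, so $\eta_N=11/D$ works. $\square$

### 2.3 Valuations in a Product Formula

Let $t_1,\dots,t_r$ be a transcendence basis of $F$. Put $F_0=k(t)$, or $F_0=\mathbb Q(t)$ if $k=\mathbb Z$. There is a standard measure space $(\Omega,\lambda)$ of valuations of $F_0$ such that $\int\log|b|_\omega\,d\lambda(\omega)=0$ for all $b\in F_0^\times$.

- If $k$ is a field, take $e^{-\mathrm{ord}_P}$ with weight $\deg P$ for each irreducible polynomial $P$, and $e^{\deg}$ with weight $1$.
- If $k=\mathbb Z$, take the $p$-adic Gauss valuations with weight $1$. Take $e^{-\mathrm{ord}_P}$ for each non-constant irreducible $P\in\mathbb Z[t]$, with weight its logarithmic Mahler measure. Finally take the points of the unit torus with algebraically independent coordinates, with Haar probability measure.

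**Lemma 2.3.** *Let $(Z_m)$ be admissible. There are integrable functions $h_m\ge0$ on $\Omega$, with $\int h_m\,d\lambda\to0$, such that $|E_w(Z_m)|\le h_m(\omega)$ whenever $w$ extends $\omega$.*

*Proof.* Let $b_1,\dots,b_s\in F_0$ be the coefficients of the minimal polynomials of the coefficients of $\Phi$. For a suitable $C$, the integrable function
$$c(\omega)=C\big(\log\max(1,|b_1|_\omega,\dots,|b_s|_\omega)+\epsilon_\omega\big)$$
bounds $c_w$ for all $w$ above $\omega$.

Let $w_1,\dots,w_l$ be the extensions of $\omega$, listed with multiplicities so that $l=[F:F_0]$ and $|N_{F/F_0}b|_\omega=\prod_i|b|_{w_i}$. By (2.3) and the product formula, $\sum_iE_{w_i}(Z_m)$ has integral zero.

Put $\eta=\eta_{|Z_m|}$. Each number $E_{w_i}(Z_m)+\eta c(\omega)$ is non-negative by Lemma 2.2. So we may take
$$h_m=\sum_i E_{w_i}(Z_m)+(l+1)\eta\,c .\qquad\square$$

**Corollary 2.4.** *Let $R$ be a normal finitely generated $k$-algebra with fraction field $F$. Let $w$ come from a height-one prime $\mathfrak p$ of $R$. Then every admissible sequence satisfies $\limsup_m\sup_zu_{Z_m,w}(z)\le0$.*

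*Proof.* By Lemmas 2.1 and 2.3, it suffices to choose the $t_i$ so that a power of $w$ restricts to an atom of $\lambda$.

Suppose that $k=\mathbb Z$ and $\mathfrak p$ contains a prime number $p$. The residue field has transcendence degree $r$ over $\mathbb F_p$. Lift a transcendence basis to $t_1,\dots,t_r$. Then $w$ restricts to a power of the $p$-adic Gauss valuation.

Otherwise the residue field has transcendence degree $r-1$ over $k$ or $\mathbb Q$. Lift a transcendence basis to $t_2,\dots,t_r$, and take $t_1$ with $0\ne t_1-2\in\mathfrak p$. Then $w$ restricts to a power of $e^{-\mathrm{ord}_{t_1-2}}$, which has weight $1$ or $\log2$. $\square$

## 3 A Maximum Principle in the Valuation

The main result of this section is the following.

**Proposition 3.1.** *Let $(Z_m)$ be admissible, let $v$ be any non-trivial valuation, and let $\nu$ be a cluster point of $(\nu_{Z_m})$ at $v$. Then $u_\nu\le0$ everywhere.*

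We write $Q_m=Q_{Z_m}$.

### 3.1 Non-archimedean Case

We first bound $u_\nu$ at the Gauss point $\zeta$. By (2.1) and (2.3), for every non-archimedean $w$ and every $n$,
$$\Big|u_{Z_m,w}(\zeta)-\frac{\log\|Q_m\|_w}{\deg Q_m}+\frac{\log\|\Phi^n\|_w}{d^n}\Big|\le d^{-n}c_w.\tag{3.1}$$

Let $\beta$ be a coefficient of $\Phi$ with $|\beta|_v=\|\Phi\|_v$. Since $\mathrm{Res}(\Phi)=1$, we have $|\beta|_v\ge1$. Fix $n$, and let $\alpha$ be a coefficient of $\Phi^n$ with $|\alpha|_v=\|\Phi^n\|_v$.

Choose finitely many generators of the field $F$ with absolute value at most $1$ at $v$. Consider the $k$-algebra generated by them, by $1/\beta$, and by the coefficients of $\Phi/\beta$ and $\Phi^n/\alpha$. Its normalization $R$ is finitely generated and lies in the valuation ring of $v$. Every valuation $w$ bounded by $1$ on $R$ satisfies
$$c_w=C_d\log|\beta|_w,\qquad\|\Phi^n\|_w=|\alpha|_w .$$

Fix a rational number $\kappa>C_dd^{-n}$. We claim that for large $m$,
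$$\frac{\log\|Q_m\|_w}{\deg Q_m}-\frac{\log|\alpha|_w}{d^n}\le\kappa\log|\beta|_w\tag{3.2}$$
at all height-one primes $w$ of $R$.

If $|\beta|_w=1$, then $c_w=0$, and both sides vanish by (2.1) and (2.4). Only finitely many height-one primes have $|\beta|_w>1$. At each of them, (3.2) holds for large $m$ by (3.1) and Corollary 2.4. This proves the claim.

Let $b$ be a coefficient of $Q_m$, and let $l$ be a sufficiently divisible positive integer. Since $R$ is normal, (3.2) gives
$$b^{\,l/\deg Q_m}\,\alpha^{-l/d^n}\,\beta^{-l\kappa}\in R .$$
Therefore (3.2) also holds at $v$. By (3.1) and (G4),
$$u_\nu(\zeta)\le(\kappa+C_dd^{-n})\log|\beta|_v .$$
The element $\beta$ does not depend on $n$. Letting $n\to\infty$ and $\kappa\to0$, we get $u_\nu(\zeta)\le0$.

Every point of type II is the Gauss point for some coordinate defined over $\bar F$, and $g_v$ does not depend on the coordinate. After a finite extension of $F$, the same argument shows that $u_\nu\le0$ at that point.

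Any other point is the end of a segment along which it is approached by points of type II. So $u_\nu\le0$ there too, by (G4) and monotone convergence. $\square$

### 3.2 Archimedean Case

**Small polydiscs.** View $F$ as a subfield of $\mathbb C$ through $v$, and assume $i\in F$. Choose a smooth affine variety $S=\operatorname{Spec}R$ over $\mathbb Q$, with function field $F$, and an étale map $(y_1,\dots,y_r):S\to\mathbb A^r$. The embedding defines a point $s_*\in S(\mathbb C)$. It lies on no proper closed subvariety defined over $\mathbb Q$.

Take a small $\rho\in\mathbb Q_{>0}$, and take $a_j\in\mathbb Q(i)$ with $|y_j(s_*)-a_j|<\rho$. The functions $t_j=(y_j-a_j)/\rho$ form a transcendence basis. Near $s_*$, the conditions $|t_j|\le1$ define a closed polydisc $\mathbb D\subset S(\mathbb C)$, which can be made arbitrarily small.

Let $\mathbb T$ be its distinguished boundary, $d\theta$ the Haar probability measure on $\mathbb T$, and $P$ the Poisson kernel of $s_*$. Almost every $s\in\mathbb T$ defines an embedding of $F$ above a point of $\Omega$.

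**Proof of Proposition 3.1.** Choose $R$ to contain the coefficients of $\Phi$. By (2.4) and normality, it contains the coefficients of every $Q_m$.

The function $G_s(A)-\log\|A\|$ is continuous on $S(\mathbb C)\times\mathbb P^1(\mathbb C)$. Given $\varepsilon>0$, choose $\mathbb D$ so small that $|G_s-G_{s_*}|\le\varepsilon$ on it. Put $\sigma_m(s)=\sup_zu_{Z_m,s}(z)$. For each $A\in\mathbb C^2$, the function $s\mapsto Q_{m,s}(A)$ is holomorphic. So (2.3) and the Poisson inequality give
$$\sigma_m(s_*)\le\varepsilon+\int_{\mathbb T}P\sigma_m\,d\theta .$$

By (2.1) we have $\sigma_m(s)\le\log2+2c_s$, which is bounded on $\mathbb T$. By Lemma 2.3, any subsequence has a further subsequence along which $E_s(Z_m)\to0$ for almost every $s\in\mathbb T$. Along it, $\limsup\sigma_m(s)\le0$ almost everywhere by Lemma 2.1. Fatou's lemma now gives $\limsup\sigma_m(s_*)\le\varepsilon$. As $\varepsilon$ is arbitrary, $\limsup\sigma_m(s_*)\le0$.

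A smooth probability measure $\tau$ has a continuous potential. Hence $\int u_\nu\,d\tau$ is a cluster value of $\int u_{Z_m,v}\,d\tau$, and it is at most zero. So $u_\nu\le0$ almost everywhere. Locally $u_\nu$ is the sum of a subharmonic function and a continuous function, so $u_\nu\le0$ everywhere. $\square$

## 4 Proof of Theorem 1.2

### 4.1 Preperiodic Points in the Fatou Set

Work over $\mathbb C_v$. Call an open subset of the analytic projective line *sparse* if each of its points has a neighborhood containing only finitely many preperiodic points of $\mathbb P^1(\mathbb C_v)$. Preimages of sparse sets under $f$ are sparse. A sparse set has measure zero for every cluster point of an admissible sequence.

The basin of an attracting periodic point $a$ is sparse. To see this, let $h$ be an iterate fixing $a$. Choose a small disc $B$ around $a$, contracted to $a$ by $h$, with $h^{-1}(a)\cap B=\{a\}$. The only preperiodic point in $B$ is $a$, and the preimages of $B$ cover the basin.

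The following lemma is essentially due to Rivera-Letelier [RL].

**Lemma 4.1.** *Let $\mathbb C_v$ be non-archimedean of characteristic zero. Let $h$ be an iterate of $f$ which maps the open unit disc bijectively onto itself. Then this disc is sparse.*

*Proof.* Preperiodic points in the disc are periodic. We may assume that one exists, and then, after translating and iterating, that $h(0)=0$. Thus
$$h(z)=a_1z+a_2z^2+\cdots,\qquad |a_1|=1,\quad |a_j|\le1 .$$
If $|a_1^n-1|=1$ for all $n\ge1$, then $|h^n(z)-z|=|z|$, and $0$ is the only periodic point. Otherwise pass to an iterate with $|a_1-1|<1$.

Rescale any smaller closed disc around $0$, with radius in $|\mathbb C_v^\times|$, to the closed unit disc. There $h(z)=z+b(z)$, where $b$ has Gauss norm $\theta<1$. The function $b$ is $\theta$-Lipschitz, and $|h^j(z)-z|\le|b(z)|$ for all $j$. Summing $b$ along the orbit gives
$$|h^\ell(z)-z-\ell\, b(z)|\le\theta\,|b(z)|.\tag{4.1}$$

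If the residue characteristic is $p>0$, replacing $h$ by $h^p$ multiplies $\theta$ by at most $\max(|p|,\theta)$. Since $|p|>0$, after finitely many such steps we have $\theta<|\ell|$ for every prime $\ell$. In residue characteristic zero this holds already. It then holds for all iterates of $h$ as well.

Now (4.1) gives $|h^\ell(z)-z|=|\ell|\,|h(z)-z|$ for every prime $\ell$, and likewise for each iterate of $h$. Hence every periodic point in the smaller disc is fixed by $h$. A rational map of degree at least two has finitely many fixed points. $\square$

### 4.2 The Projective Line

**Proposition 4.2.** *Let $F$ have characteristic zero, let $f\in F(z)$ have degree at least two, and let $(Z_m)$ be admissible. Then $\nu_{Z_m}\to\mu$ at every non-trivial valuation $v$.*

*Proof.* Let $\nu$ be a cluster point. Proposition 3.1 gives $u_\nu\le0$, and (G1) gives $\int u_\nu\,d\mu=0$. So $\{u_\nu\ge0\}$ has full $\mu$-measure. This set is closed, because $u_\nu$ is upper semicontinuous. By (G3),
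$$u_\nu=0\quad\text{on }J.\tag{4.2}$$

It suffices to show that $\nu(U)=0$ for every Fatou component $U$. Then $\nu$ is supported on $J$, its energy $-\int u_\nu\,d\nu$ vanishes, and $\nu=\mu$ by (G2).

We may assume that $U$ contains a preperiodic point. So an iterate maps $U$ to a periodic component $V$ containing a periodic point.

If $v$ is archimedean, then $V$ is an attracting basin or a Siegel disc. The only preperiodic point of a Siegel disc is its center. In both cases $U$ is sparse.

Let $v$ be non-archimedean. By Rivera-Letelier's classification ([RL]; see [Ben, Ch. 9] for general fields), there are two cases. Either $V$ lies in the basin of an attracting periodic point, or an iterate of $f$ is bijective on $V$ and $\partial V$ is a finite set of points of type II. In the first case $U$ is sparse, so assume the second.

Suppose that $\mu$ has an atom. By [FRL10, Théorème E], $f$ is then conjugate to a map with good reduction. So $V$ is an open residue disc, and $U$ is sparse by Lemma 4.1.

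Suppose that $\mu$ has no atom. The boundary of $U$ consists of finitely many points $\xi_1,\dots,\xi_s\in J$ of type II. Let $\xi$ be one of them, and let $B$ be a connected component of the complement of $\xi$. Let $z$ tend to $\xi$ along a segment in $B$, at distance $\rho$ from $\xi$. Then $j_\xi(z,\cdot)/\rho$ converges boundedly to the characteristic function of $B$. By (G4) and (4.2),
$$(\mu-\nu)(B)=\lim_{\rho\to0}\frac{u_\nu(z)}{\rho}\le0 .$$
The sum of these numbers over all $B$ is $\nu(\{\xi\})\ge0$. Hence $\mu(B)=\nu(B)$ for every $B$.

Let $B_i$ be the component of the complement of $\xi_i$ that contains $U$. Then $U=\bigcap_iB_i$, and the complements of the $B_i$ are pairwise disjoint. Therefore
$$\nu(U)=1-\sum_i\big(1-\nu(B_i)\big)=1-\sum_i\big(1-\mu(B_i)\big)=\mu(U)=0 .\qquad\square$$

Characteristic zero was used only in Lemma 4.1. So Proposition 4.2 also holds in positive characteristic at every valuation where $f$ does not have potentially good reduction.

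### 4.3 General Curves

It suffices to prove that admissible sequences on $X$ are equidistributed. Indeed, suppose that Theorem 1.2 fails. Then for some continuous $\varphi$ and some $\varepsilon>0$, infinitely many distinct Galois orbits satisfy $\int\varphi\,d\nu_x\ge\int\varphi\,d\mu+\varepsilon$. Unions of more and more of them form an admissible sequence with the same inequality.

The statement for admissible sequences can be checked after a finite extension of $F$ and after normalizing $X$. A smooth curve with an endomorphism of degree at least two has genus at most one. Proposition 4.2 covers genus zero.

In genus one, take a fixed point of $f$ as origin. Then $f$ is an isogeny, and the preperiodic points are the torsion points. The measure $\mu$ is the Haar measure of a compact group $\Sigma$. This group is $X(\mathbb C)$ in the archimedean case. Otherwise it is the skeleton, which is a point or a circle. Torsion points act on $\Sigma$ by a dense group of translations.

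Let $\pi:X\to X/\{\pm1\}=\mathbb P^1$. The Lattès map induced by $[2]$ has canonical measure $\pi_*\mu$. Let $\tau$ be a torsion point. The measure $\pi_*\nu_{Z_m+\tau}$ is a convex combination of the uniform measures on two sets which are Galois-stable over $F(\tau)$. These are the points with one preimage in $Z_m+\tau$ and the points with two. A set of bounded size has weight tending to zero. So Proposition 4.2 gives $\pi_*\nu_{Z_m+\tau}\to\pi_*\mu$.

Let $\nu$ be a cluster point of $(\nu_{Z_m})$, and put $\iota_\tau(z)=-z-2\tau$. We have shown that
$$\nu+(\iota_\tau)_*\nu=2\mu\quad\text{for every torsion point }\tau .$$
Thus $\nu$ is supported on $\Sigma$. It is also invariant under each $\iota_0\circ\iota_\tau$, which is translation by $2\tau$. Hence $\nu=\mu$. This proves Theorem 1.2. $\square$

## 5 Proof of Theorem 1.3 and Its Consequences

### 5.1 Equidistribution on Average

Keep the notation of §1.2, and put $n=\dim X$. In this subsection we assume $i\in F$. Let $K$ be the algebraic closure of $\mathbb Q$ in $F$.

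Choose $S$ as in §3.2, viewed as a variety over $K\subset\mathbb C$. After shrinking $S$, the system extends to a polarized system on a flat family $\mathcal X\subset\mathbb P^M_S$ with integral fibers.

The canonical metric is continuous and semipositive on $\mathcal X(\mathbb C)$. Its curvature current $\Theta$ satisfies $f^*\Theta=q\Theta$. The normalized slices of $\Theta^n$ are the canonical measures $\mu_s$ of the fibers, and they depend continuously on $s$.

We use the following theorem of Yuan and Zhang [YZ, Thm. 6.2.3, Lem. 5.4.4].

> Consider a polarized dynamical system over a smooth quasi-projective variety over a number field. Let $Y$ be a closed subvariety of the total space. Suppose that the top power of the canonical curvature current is a non-zero measure on $Y(\mathbb C)$. Let a generic sequence of algebraic points of $Y$ have canonical heights tending to zero. Then its Galois orbits are equidistributed for the normalization of this measure.

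Let $(x_m)$ be a generic sequence of preperiodic points. Let $\Gamma_m\subset\mathcal X$ be the closure of $x_m$, which is finite over $S$. Over the open set where $\Gamma_m\to S$ is étale, let $\nu_{m,s}$ be the uniform measure on the fiber over $s$. This open set contains $s_*$, and $\nu_{m,s_*}=\nu_{x_m}$.

For a continuous function $\psi$ on $\mathcal X(\mathbb C)$, put
$$H_m(s)=\int\psi\,d\nu_{m,s},\qquad H(s)=\int\psi\,d\mu_s .$$

**Lemma 5.1.** *For every polydisc $\mathbb D$ as in §3.2, one has $\int_{\mathbb T}P\,(H_m-H)\,d\theta\to0$.*

*Proof.* Let $\mathcal X\times(\mathbb P^1)^r$ carry the product of $f$ and the $q$-th power maps. Identify $\mathcal X$ with the graph $Y$ of $(t_1,\dots,t_r)$. The canonical curvature on $Y$ is
$$\Theta+\sum_jdd^c\log^+|t_j| .$$

Expand its $(n+r)$-th power. Terms with fewer than $n$ factors $\Theta$ vanish for dimension reasons. Consider a term with $l>n$ factors $\Theta$, and its mass over a compact subset of $S(\mathbb C)$. Pullback by $f$ multiplies this mass both by $q^l$ and by $\deg f=q^n$, so the term vanishes.

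The remaining term lies over the preimage of the unit torus. Near $\mathbb D$ it is a positive multiple of $\int_{\mathbb T}\mu_s\,d\theta(s)$. Thus the theorem of Yuan and Zhang applies to $Y$.

Extend $P$ to a continuous function $\chi$ with compact support in a small neighborhood of $\mathbb D$. Put $\Psi=\chi\cdot(\psi-H)$. This function has integral zero for the limit measure.

Let $\tau\in\mathbb G_m^r(\bar K)$ be a torsion point. Let $W_{m,\tau}$ be the set of points of $\Gamma_m$ above the Galois conjugates of $\tau$. It is Galois-stable, and its points have canonical height zero.

Fix $m$, and let $\tau$ run through a generic sequence. Its Galois orbits are equidistributed on the unit torus [Bil]. The function $H_m$ is bounded on $\mathbb T$ and continuous outside a closed null set. Hence the average of $\Psi$ on $W_{m,\tau}$ tends to
$$\frac1{[F:K(t)]}\int_{\mathbb T}P\,(H_m-H)\,d\theta .\tag{5.1}$$

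List the proper closed subsets of $\mathcal X$ defined over $K$ as $Y_1,Y_2,\dots$. Choose $\tau_m$ with the following two properties.

- The average of $\Psi$ on $W_{m,\tau_m}$ is within $1/m$ of (5.1).
- The set $W_{m,\tau_m}$ avoids every $Y_j$ with $j\le m$ that does not contain $\Gamma_m$.

Each $Y_j$ contains $\Gamma_m$ for only finitely many $m$. So any choice of one point from each $W_{m,\tau_m}$ is a generic sequence. By the theorem of Yuan and Zhang, the averages tend to zero. Hence so does (5.1). $\square$

### 5.2 Proof of Theorem 1.3

The function $\gamma$ extends continuously to $\mathcal X(\mathbb C)$. It satisfies $dd^c\gamma=\omega_{\mathrm{FS}}-\Theta$, where $\omega_{\mathrm{FS}}$ is the Fubini–Study form of $\mathbb P^M$. Choose $C>0$ with $C\omega_{\mathrm{FS}}\pm dd^c\varphi\ge0$. Let $\psi$ be either of the functions $C\gamma\pm\varphi$. The theorem follows from
$$\limsup_m\int\psi\,d\nu_{x_m}\le\int\psi\,d\mu .\tag{5.2}$$
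A Galois orbit over $F$ is a union of at most two orbits over $F(i)$. So in proving (5.2) we may assume $i\in F$.

Let $x(s)$ be a local holomorphic section of $\Gamma_m$. It satisfies $f^a\circ x=f^b\circ x$ for some $a>b$. Hence $(q^a-q^b)\,x^*\Theta=0$, and
$$dd^c(\psi\circ x)=x^*(C\omega_{\mathrm{FS}}\pm dd^c\varphi)\ge0 .$$
So $H_m$ is plurisubharmonic outside a proper analytic subset. It is locally bounded, so it extends plurisubharmonically across that subset.

The Poisson inequality and Lemma 5.1 give
$$\limsup_mH_m(s_*)\le\limsup_m\int_{\mathbb T}PH_m\,d\theta=\int_{\mathbb T}PH\,d\theta .$$
Shrink $\mathbb D$ to $s_*$. Since $H$ is continuous, the right side tends to $H(s_*)$. This is (5.2). $\square$

### 5.3 Proof of Corollary 1.4

(1) Take $L=\mathcal O(1,\dots,1)$ with its monomial basis. Then $\gamma$ is the sum of the pullbacks of the corresponding functions on the factors. Also $\mu$ is the product of the canonical measures of the $f_i$.

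Each coordinate of a generic sequence is a generic sequence in $\mathbb P^1$. The projections map the uniform measure on a Galois orbit to the uniform measure on a Galois orbit. So Theorem 1.2 gives $\delta(x_m)\to0$, and Theorem 1.3 gives equidistribution.

(2) By uniform approximation we may assume that $\varphi$ is $C^2$. Fix $\eta>0$. There is a proper closed subset $Y\subset\mathbb P^M_F$ such that
$$\Big|\int\varphi\,d\nu_x-\int\varphi\,d\mu\Big|\le C\delta(x)+\eta\tag{5.3}$$
for all preperiodic $x\notin Y$. Otherwise, since $F$ is countable, we could choose a generic sequence contradicting Theorem 1.3.

By Briend–Duval [BD], the measures $\nu_{\mathrm{Per}_j}$ converge to $\mu$. The set $\mathrm{Per}_j$ is Galois-stable, so the average of $\delta$ over it is
$$\int\gamma\,d\mu-\int\gamma\,d\nu_{\mathrm{Per}_j}\longrightarrow0 .$$
Since $\mu(Y)=0$, the proportion of $\mathrm{Per}_j$ lying in $Y$ also tends to zero. Both sides of (5.3) are bounded. Averaging (5.3) shows that the upper limit of the averages in (2) is at most $\eta$. As $\eta$ is arbitrary, the limit is zero. $\square$
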